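\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\TV}{d_{\mathrm{TV}}}

\title{Equal-Weight Discretization of the $L_1$ Norm\\ with Linearly Many Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of replacing the $L_1$ norm on an $N$-dimensional function space by a plain average over $m$ points. The only assumption is the Nikol'skii inequality $\|f\|_\infty^2\le KN\|f\|_2^2$. We prove that $m=O(KN/\eps^2)$ points give relative error $\eps$, and this order is optimal. Earlier bounds for equal weights lost a logarithm, and a linear bound was known only with freely chosen weights. In particular, the $L_1$ norm of trigonometric polynomials with any $N$ frequencies is discretized by $O(N)$ equally weighted points, which settles the $L_1$ Marcinkiewicz problem for hyperbolic crosses. The main step is a dimension-free $\ell_1$ counterpart of the Kadison--Singer theorem in Weaver's form. Its proof resembles an argument from real phase retrieval: a sufficiently robust linear guarantee passes to the moduli of the measurements by a pigeonhole argument on signs. We also obtain a sampling theorem for integrable band-limited functions with an arbitrary compact spectrum.
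\end{abstract}

\section{Introduction}
\subsection{The sampling discretization problem}
Integral norms are replaced by finite sums throughout approximation theory, signal processing and numerical analysis; see the surveys \cite{DPTT,KKLT}. Let $(\Omega,\mu)$ be a probability space and $X$ an $N$-dimensional space of real or complex functions on $\Omega$. The Marcinkiewicz problem in $L_1$ reads:
\begin{equation}\tag{MZ}\label{eq:MZ}
\begin{cases}
\text{Find $t_1,\dots,t_m\in\Omega$, with $m$ as small as possible, such that}\\[2pt]
(1-\eps)\|f\|_1\le \frac1m\sum_{j=1}^m|f(t_j)|\le(1+\eps)\|f\|_1\quad\text{for all } f\in X .
\end{cases}
\end{equation}
Points may be repeated. Clearly $m\ge N$ if $\eps<1$. No upper bound in terms of $N$ alone is possible, since $X$ may contain the indicator of a very small set. The usual way to exclude this is the Nikol'skii inequality
\begin{equation}\tag{NI}\label{eq:NI}
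|f(t)|^2\le\Lambda\|f\|_2^2\qquad\text{for all } f\in X,\ t\in\Omega ,
\end{equation}
where one often writes $\Lambda=KN$. The model case is the space $\mathcal T(Q)$ of trigonometric polynomials with frequencies in a finite set $Q\subset\Z^d$, for which $\Lambda=N=|Q|$.

When $Q$ is a box, a regular grid solves \eqref{eq:MZ} with $m\le C(d,\eps)|Q|$. The question we address is whether $m=O(N)$ is possible for every space satisfying \eqref{eq:NI} with bounded $K$. It has been open even for hyperbolic crosses; see \cite{Tem17,DPTT,KKLT}.

\subsection{Prior work}
\paragraph{Equal weights}
For the $L_2$ norm, $O(KN)$ points suffice \cite{NOU,LT}. This rests on the solution by Marcus, Spielman and Srivastava \cite{MSS} of the Kadison--Singer problem in Weaver's formulation \cite{Weaver}. For the $L_1$ norm, Temlyakov \cite{Tem17} treated hyperbolic crosses up to logarithmic factors. Under \eqref{eq:NI}, with $K$ and $\eps$ fixed, the bound $O(N\log^3N)$ was proved in \cite{DPSTT}. The best bound we know of is $O(N\log N)$, due to Dai, Kosov and Temlyakov \cite{DKT}. On the negative side, Freeman and Ghoreishi \cite{FG} showed that under the weaker assumption $\|f\|_\infty\le 2N\|f\|_1$, one may need of the order of $N\log N/\log\log N$ points.

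\paragraph{Free weights}
If $1/m$ is replaced by arbitrary weights, the problem becomes that of approximating a zonoid by a zonotope with few segments. Improving on \cite{BLM}, Talagrand \cite{Tal} obtained $O(N\eps^{-2}\log N)$ points. Reis and Rothvoss \cite{RR} recently removed the logarithm. Their argument uses fractional colourings, so the weights it produces are unequal. The same distinction exists in $L_2$, where the weighted theorem \cite{BSS} came several years before \cite{MSS}.

\paragraph{Vector balancing}
Guo, Fang and Lu \cite{GFL} proved the Koml\'os conjecture by constructing full signings from densities that change little under translation. Their starting estimate builds on the Fisher information approach of Smirnov and Vershynin, and their proof was simplified by Karingula and Lovett \cite{KL}. Akbas and Sra \cite{AS} used the signing theorem of \cite{GFL} to give a new proof of Kadison--Singer. A direct application of that theorem to the evaluation functionals controls $\sum_i\pm f(t_i)$, whereas \eqref{eq:MZ} calls for $\sum_i\pm|f(t_i)|$.

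\paragraph{Real phase retrieval}
Godeme and Fadili \cite[Section~3.2]{GF}, extending an argument of Voroninski and Xu \cite{VX}, pass from linear measurements to their moduli as follows. Once the unknown signs are fixed the problem is linear, and one of the two sign classes contains half of the measurements. Hence a linear recovery guarantee that holds on every half of the measurements yields a phaseless one. For Gaussian measurements this costs only a constant factor in the sample size.

\subsection{Contributions and relation to prior work}
We prove that under \eqref{eq:NI}, problem \eqref{eq:MZ} has a solution for every $m\ge C\Lambda/\eps^2$, where $C$ is an absolute constant (Corollary~\ref{cor:MZ}). This removes the logarithm from \cite{DKT} and is optimal. It contains the weighted theorem of \cite{RR}. It follows from a sampling theorem whose constants do not involve the dimension (Theorem~\ref{thm:main}), and which therefore also applies to band-limited functions. On the way we show that a Parseval frame with small vectors splits into two parts, each carrying about half of the $\ell_1$ norm of every coefficient sequence (Corollary~\ref{cor:KS}).

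Our route resembles the linear-to-phaseless reduction of \cite{GF}, but takes a different form. We attach an auxiliary random sign, taken in the unit disk, to each measurement. The robust linear guarantee is now a weight function on these signs that is barely affected when one of them is resampled. The pigeonhole step is applied to one measurement at a time: any set containing more than half of the auxiliary signs contains one that agrees with the unknown sign of that measurement. Lemma~\ref{lem:transfer} is a quantitative version of this observation, and its loss does not accumulate with the number of measurements. The second ingredient, Lemma~\ref{lem:density}, derives the linear guarantee from \eqref{eq:NI}.

Several tools are borrowed. The rounding to signs is that of \cite{GFL,KL}. Rearranging one coordinate at a time is familiar from shifting proofs of the Sauer--Shelah lemma and from Ehrhard symmetrization. The change of variables in Lemma~\ref{lem:density} is of the kind used by Barthe \cite{Barthe}. Repeated halving is standard \cite{Tal,NOU}, and the selection of one point from each pair appears for $L_2$ in \cite{Bownik}.

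\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and records two tools. Section~\ref{sec:balance} deals with signed sums of moduli. Section~\ref{sec:discr} contains the sampling theorem and its applications. Two technical proofs are given in the appendix.

\section{Notations and preliminaries}\label{sec:prelim}
\paragraph{Vectors and matrices}
We write $\|\cdot\|$ for the Euclidean norm and the associated operator norm, $(e_i)$ for the standard basis, and $[M]=\{1,\dots,M\}$. We identify $\C$ with $\R^2$, where the norm is written $|\cdot|$.

\paragraph{Function spaces}
From now on $(\Omega,\mu)$ is a $\sigma$-finite measure space. The space $X\ne\{0\}$ is a finite-dimensional real vector space of functions $\Omega\to\C$, contained in $L_1(\mu)\cap L_2(\mu)$. This covers both real and complex spaces. Under \eqref{eq:NI} we have $\|f\|_2\le\sqrt\Lambda\|f\|_1$, and both $\|\cdot\|_1$ and $\|\cdot\|_2$ are norms on $X$. Fix a linear isometry $x\mapsto f_x$ from $\R^n$ onto $(X,\|\cdot\|_2)$, and write $f_x(t)=B_tx$ with $B_t\in\R^{2\times n}$. Then
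\begin{equation}\label{eq:iso}
\int_\Omega B_t^\top B_t\,d\mu(t)=\mathrm{Id}_n,\qquad \|B_t\|^2\le\Lambda,\qquad \operatorname{tr}(B_tB_t^\top)\le2\Lambda .
\end{equation}

\paragraph{Rearrangements}
Let $\lambda$ be the uniform probability on $(-1,1)$. Let $\nu$ be the law of the first two coordinates of a uniform point on the unit sphere of $\R^3$. It is carried by the closed unit disk $\mathbb D$. By Archimedes' theorem, its projection onto any direction is $\lambda$. Hence
\begin{equation}\label{eq:arch}
\nu\{u:\ip{u,y}\ge s|y|\}\ge\frac{1-s}2\qquad\text{for all } y\in\R^2,\ s\in(-1,1).
\end{equation}
For a bounded Borel function $\varphi\ge0$ on $\mathbb D$ and $s\in(-1,1)$, put
\[
\varphi^*(s)=\sup\Big\{a\ge0:\ \nu(\varphi>a)>\frac{1+s}2\Big\},\qquad \sup\emptyset=0 .
\]
Since $a\mapsto\nu(\varphi>a)$ is non-increasing and right-continuous, for every $a\ge0$ we have
\begin{equation}\label{eq:level}
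\varphi^*(s)>a\iff\nu(\varphi>a)>\frac{1+s}2 .
\end{equation}
In particular, rearrangement preserves joint measurability in any additional variables.

\begin{lemma}\label{lem:rearr}
The law of $\varphi^*$ under $\lambda$ is the law of $\varphi$ under $\nu$. Moreover, $\int|\varphi^*-\psi^*|\,d\lambda\le\int|\varphi-\psi|\,d\nu$.
\end{lemma}
\begin{proof}
By \eqref{eq:level}, $\{\varphi^*>a\}$ is the interval with left endpoint $-1$ and $\lambda$-measure $\nu(\varphi>a)$. This is the first claim. Such intervals are nested, so
\[
\int|\varphi^*-\psi^*|\,d\lambda=\int_0^\infty|\nu(\varphi>a)-\nu(\psi>a)|\,da\le\int|\varphi-\psi|\,d\nu.\qedhere
\]
\end{proof}

\paragraph{Preliminaries from probability theory}
We denote by $\TV$ the total variation distance between the laws of two random vectors, that is, half the $L_1$ distance between their densities. The following is \cite[Lemma~1.4]{KL}, an elementary form of the signing theorem of \cite{GFL}. For completeness, its proof is recalled in Appendix~\ref{app:KL}.

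\begin{lemma}[Karingula--Lovett]\label{lem:KL}
Let $Y$ be a finitely supported random vector in $\R^d$. Suppose that $v_1,\dots,v_k\in\R^d$ satisfy $\TV(Y,Y+6v_j)\le1/3$ for all $j$. Then there are signs $\zeta_j\in\{\pm1\}$ such that $\E Y+\sum_j\zeta_jv_j$ lies in the convex hull of the support of $Y$.
\end{lemma}

\section{Balancing Moduli}\label{sec:balance}
\subsection{From linear to phaseless inequalities}
In this subsection and the next, $B_1,\dots,B_M\in\R^{2\times n}$ are arbitrary matrices, $h$ is a norm on $\R^n$, and $\eta>0$. We assume that there is a bounded Borel probability density $\rho$ on $\R^n$ such that:
\begin{enumerate}[label=\textbf{(H.\arabic*)},leftmargin=3.5em]
\item\label{H1} if $\rho(\xi)>0$, then $\ip{\xi,x}\le h(x)$ for all $x\in\R^n$;
\item\label{H2} $\int|\rho(\xi+B_i^\top u)-\rho(\xi)|\,d\xi\le\eta$ for all $i\in[M]$ and $|u|\le2$.
\end{enumerate}
These conditions concern only the linear measurements. Their moduli define the convex set
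\[
\mathcal C=\Big\{s\in\R^M:\ \sum_{i=1}^Ms_i|B_ix|\le h(x)\ \text{ for all } x\in\R^n\Big\}.
\]

\begin{lemma}\label{lem:transfer}
Under \ref{H1} and \ref{H2}, there is a random vector $S$ with values in $\mathcal C\cap[-1,1]^M$ such that, for all $i\in[M]$ and $\tau\in\R$,
\[
|\E S_i|\le\eta\qquad\text{and}\qquad\TV(S,S+\tau e_i)\le\eta+|\tau|/2 .
\]
\end{lemma}

\begin{proof}
For $0\le k\le M$, equip $\R^n\times(-1,1)^k\times\mathbb D^{M-k}$ with the measure $d\xi\otimes\lambda^{\otimes k}\otimes\nu^{\otimes(M-k)}$. We define functions $w_k(\xi,s_1,\dots,s_k,u_{k+1},\dots,u_M)$ on these spaces. Start with
\[
w_0(\xi,u_1,\dots,u_M)=\rho\Big(\xi+\sum_{i=1}^MB_i^\top u_i\Big).
\]
Obtain $w_k$ from $w_{k-1}$ by rearranging in $u_k$, with all other variables fixed; the new variable is $s_k$. By Lemma~\ref{lem:rearr}, each $w_k$ has integral $1$.

\smallskip\noindent\emph{Step 1: support.} We claim that wherever $w_k>0$,
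\begin{equation}\label{eq:support}
\ip{\xi,x}+\sum_{i\le k}s_i|B_ix|+\sum_{i>k}\ip{u_i,B_ix}\le h(x)\qquad\text{for all } x\in\R^n .
\end{equation}
For $k=0$ this is \ref{H1}. Suppose it holds for $k-1$. Fix a point where $w_k>0$, and fix $x$. By \eqref{eq:level}, the set of $u_k$ for which $w_{k-1}>0$, the other variables being unchanged, has $\nu$-measure greater than $(1+s_k)/2$. By \eqref{eq:arch}, the set of $u_k$ with $\ip{u_k,B_kx}\ge s_k|B_kx|$ has measure at least $(1-s_k)/2$. The two sets therefore intersect. The induction hypothesis at a common point gives \eqref{eq:support} for this $x$.

\smallskip\noindent\emph{Step 2: influences.} Let $I_i(w_k)=\iint|w_k(\omega)-w_k(\omega')|$. Here $\omega'$ is obtained from $\omega$ by replacing its variable of index $i$ (either $s_i$ or $u_i$) by an independent copy, and we integrate over $\omega$ and this copy. Integrating first in $\xi$ and using \ref{H2}, we get $I_i(w_0)\le\eta$. The first part of Lemma~\ref{lem:rearr} gives $I_k(w_k)=I_k(w_{k-1})$. The second part gives $I_i(w_k)\le I_i(w_{k-1})$ for $i\ne k$. Thus $I_i(w_M)\le\eta$ for every $i$.

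\smallskip\noindent\emph{Step 3: conclusion.} Let $S$ have density $q(s)=\int w_M(\xi,s)\,d\xi$ with respect to $\lambda^{\otimes M}$. If $q(s)>0$, then \eqref{eq:support} holds with $k=M$ for some $\xi$. Averaging the inequalities for $x$ and $-x$ removes $\xi$, so $s\in\mathcal C$.

Let $q_i$ be the average of $q$ over $s_i$. By Step~2, $\int|q-q_i|\,d\lambda^{\otimes M}\le\eta$. Hence
\[
|\E S_i|=\Big|\int s_i(q-q_i)\,d\lambda^{\otimes M}\Big|\le\eta .
\]
Under $q_i$, the $i$-th coordinate is uniform on $(-1,1)$ and independent of the others. Shifting it by $\tau$ changes the law by at most $|\tau|/2$ in total variation. The laws with densities $q$ and $q_i$ are at distance at most $\eta/2$, and the triangle inequality gives the last claim.
\end{proof}

\subsection{Deterministic balancing condition}
\begin{theorem}\label{thm:det}
Suppose that $M$ is even and that \ref{H1} and \ref{H2} hold with $\eta\le1/24$. Then there is $\sigma\in\{\pm1\}^M$, with $\sigma_{2j}=-\sigma_{2j-1}$ for all $j$, such that
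\[
\Big|\sum_{i=1}^M\sigma_i|B_ix|\Big|\le72\Big(h(x)+2\eta\sum_{i=1}^M|B_ix|\Big)\qquad\text{for all } x\in\R^n .
\]
\end{theorem}

\begin{proof}
Take $S$ from Lemma~\ref{lem:transfer} and a positive integer $r$ with $\gamma=1/(12r)\le\eta$. Let $T$ be obtained by rounding each coordinate of $S$ down to $\gamma\Z$. Lowering coordinates preserves $\mathcal C$, so $T$ takes finitely many values, all in $\mathcal C$. Its mean $b$ satisfies $|b_i|\le2\eta$. Rounding commutes with translation by $\pm e_i/12$ and does not increase $\TV$. Therefore
\[
\TV(T,T\pm e_i/12)\le\eta+1/24\le1/12 .
\]

Let $T'$ be an independent copy of $T$, and set
\[
Y=(T,T'),\qquad d_j=e_{2j-1}-e_{2j},\qquad v_j=\tfrac1{72}(d_j,-d_j),\qquad j\in[M/2].
\]
Adding $6v_j$ shifts four coordinates of $Y$ by $\pm1/12$, so $\TV(Y,Y+6v_j)\le1/3$. Apply Lemma~\ref{lem:KL} and put $\sigma=\sum_j\zeta_jd_j$. Since $\mathcal C\times\mathcal C$ is convex, both $b+\sigma/72$ and $b-\sigma/72$ lie in $\mathcal C$. This means that, for all $x$,
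\[
\frac1{72}\Big|\sum_i\sigma_i|B_ix|\Big|\le h(x)-\sum_ib_i|B_ix|\le h(x)+2\eta\sum_i|B_ix| .\qedhere
\]
\end{proof}

\subsection{Balancing under a Nikol'skii inequality}
We now verify \ref{H1} and \ref{H2} when $h$ is a multiple of the $L_1$ norm on $X$. The relevant convex body is the zonoid
\[
Z=\{\xi\in\R^n:\ \ip{\xi,x}\le\|f_x\|_1\ \text{ for all } x\in\R^n\}.
\]

\begin{lemma}\label{lem:density}
Under \eqref{eq:NI}, there is a continuous probability density $\rho$ on $\R^n$, vanishing outside $Z$, such that
\[
\int|\rho(\xi+v)-\rho(\xi)|\,d\xi\le\pi\sqrt{2\Lambda}\,\|v\|\qquad\text{for all } v\in\R^n .
\]
\end{lemma}
The proof is given in Appendix~\ref{app:density}.

\begin{theorem}\label{thm:pairs}
Assume \eqref{eq:NI}. Let $M$ be even, $t_1,\dots,t_M\in\Omega$ and $0<\eta\le1/24$. Then there are signs with $\sigma_{2j}=-\sigma_{2j-1}$ such that
\[
\Big|\sum_{i=1}^M\sigma_i|f(t_i)|\Big|\le72\Big(\frac{9\Lambda}\eta\|f\|_1+2\eta\sum_{i=1}^M|f(t_i)|\Big)\qquad\text{for all } f\in X .
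\]
\end{theorem}

\begin{proof}
Let $\theta=9\Lambda/\eta$, $h(x)=\theta\|f_x\|_1$ and $B_i=B_{t_i}$. With $\rho$ from Lemma~\ref{lem:density}, the density $\theta^{-n}\rho(\cdot/\theta)$ satisfies \ref{H1}. For $|u|\le2$ we have $\|B_i^\top u\|\le2\sqrt\Lambda$. The integral in \ref{H2} is thus at most $2\sqrt2\,\pi\Lambda/\theta\le\eta$. Apply Theorem~\ref{thm:det}.
\end{proof}

\begin{corollary}[Kadison--Singer in $\ell_1$]\label{cor:KS}
Let $a_1,\dots,a_M\in\C^N$ satisfy $\sum_ia_ia_i^*=\mathrm{Id}_N$ and $\|a_i\|^2\le\delta$. Then there are signs $\sigma_i$ such that
\[
\Big|\sum_{i=1}^M\sigma_i|\ip{x,a_i}|\Big|\le612\sqrt\delta\,\sum_{i=1}^M|\ip{x,a_i}|\qquad\text{for all } x\in\C^N .
\]
\end{corollary}

\begin{proof}
The claim is trivial if $\sqrt\delta>1/48$. Otherwise, add a zero vector if $M$ is odd. The functions $i\mapsto\ip{x,a_i}$ satisfy \eqref{eq:NI} for the counting measure, with $\Lambda=\delta$. Apply Theorem~\ref{thm:pairs} with $t_i=i$ and $\eta=2\sqrt\delta$.
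\end{proof}

\section{Equal-Weight Discretization}\label{sec:discr}
Throughout this section, $C_0=2100$. We have not tried to optimize it.

\subsection{General sampling theorem}
\begin{theorem}\label{thm:main}
Assume \eqref{eq:NI} and let $D\ge C_0^2\Lambda$. Let $\mu_1,\dots,\mu_m$ be probability measures with $\sum_j\mu_j\le D\mu$, and let $\Omega_j$ be measurable sets with $\mu_j(\Omega_j)=1$. Then there are points $t_j\in\Omega_j$ such that
\[
\Big|\sum_{j=1}^m|f(t_j)|-\sum_{j=1}^m\int|f|\,d\mu_j\Big|\le C_0\sqrt{\Lambda D}\,\|f\|_1\qquad\text{for all } f\in X .
\]
\end{theorem}

\begin{proof}
Put $A(f)=\sum_j\int|f|\,d\mu_j$, so that $A(f)\le D\|f\|_1$. A \emph{sample of level $\ell$} consists of $2^\ell$ points of $\Omega_j$ for each $j\in[m]$. For such a sample, let $A_\ell(f)$ be $2^{-\ell}$ times the sum of $|f|$ over its $2^\ell m$ points.

Draw the points of the $j$-th group independently from $\mu_j$. By the law of large numbers, almost surely $A_k(f)\to A(f)$ as $k\to\infty$ for all $f$ in a countable dense subset of $X$. By \eqref{eq:NI}, all these functionals are $m\sqrt\Lambda$-Lipschitz for $\|\cdot\|_2$. The convergence is therefore uniform on the compact set $\{f\in X:\|f\|_1=1\}$. Hence there is a sample of some level $k$ with $|A_k(f)-A(f)|\le\sqrt{\Lambda D}\,\|f\|_1$ on $X$.

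We construct samples of levels $\ell=k,k-1,\dots,0$ such that
\begin{equation}\label{eq:induct}
|A_\ell(f)-A(f)|\le\Big(1+864\sum_{i=\ell+1}^k2^{-i/2}\Big)\sqrt{\Lambda D}\,\|f\|_1\qquad\text{for all } f\in X .
\end{equation}
The bracket is less than $1+864/(\sqrt2-1)<C_0$. So the case $\ell=0$ is the theorem.

Suppose that \eqref{eq:induct} holds at level $\ell\ge1$. Since $C_0\sqrt{\Lambda D}\le D$, we have $A_\ell(f)\le2D\|f\|_1$. Pair the points inside each group and apply Theorem~\ref{thm:pairs} with
\[
\eta=\tfrac32\sqrt{2^{-\ell}\Lambda/D}\le1/24 .
\]
The points with sign $+1$ form a sample of level $\ell-1$, and
\begin{align*}
|A_{\ell-1}(f)-A_\ell(f)|=2^{-\ell}\Big|\sum_i\sigma_i|f(t_i)|\Big|
&\le72\Big(\frac{9\Lambda2^{-\ell}}\eta+4D\eta\Big)\|f\|_1\\
&=864\cdot2^{-\ell/2}\sqrt{\Lambda D}\,\|f\|_1 .
\end{align*}
This gives \eqref{eq:induct} at level $\ell-1$.
\end{proof}

\subsection{Bounds for probability spaces}
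\begin{corollary}\label{cor:MZ}
Let $\mu$ be a probability measure, assume \eqref{eq:NI}, and let $0<\eps\le1$. Then \eqref{eq:MZ} has a solution for every integer $m\ge C_0^2\Lambda/\eps^2$.
\end{corollary}
\begin{proof}
Take $\mu_j=\mu$ and $D=m$ in Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}\
\begin{itemize}
\item By Lewis' theorem \cite{Lewis}, an $N$-dimensional subspace of $\ell_1^M$ becomes, after an $L_1$-isometric change of density, a space on a probability space with an orthonormal basis satisfying $\sum_k|\phi_k|^2\equiv N$. Then $\Lambda=N$, and Corollary~\ref{cor:MZ} recovers the $O(N/\eps^2)$ weighted bound of \cite{RR}.

\item The order $KN/\eps^2$ is optimal, already for $\eps$ down to about $N^{-1/2}$. In that range there are graphs on $N+1$ vertices whose weighted cut sparsifiers all need $cN/\eps^2$ edges \cite{AKW}; see also \cite[Section~1]{RR}. Put the range of the signed incidence matrix in Lewis' position, on a set $\Omega_0$ of measure $1/K$, and extend by zero. This space satisfies \eqref{eq:NI} with $\Lambda=KN$. Any solution of \eqref{eq:MZ} has $m_0\ge cN/\eps^2$ points in $\Omega_0$. Averaging the upper bound in \eqref{eq:MZ} over a standard Gaussian $f$ gives $m_0/m\le2/K$. Thus $m\ge cKN/(2\eps^2)$.

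\item The argument does not provide a polynomial-time construction. Nor does it cover $L_p$ for $1<p<2$, since Lemma~\ref{lem:transfer} requires each summand to be the modulus of a linear function.
\end{itemize}
\end{remark}

\paragraph{Trigonometric polynomials}
For $f\in\mathcal T(Q)$, the Cauchy--Schwarz inequality gives $\|f\|_\infty^2\le|Q|\|f\|_2^2$, with respect to the normalized Lebesgue measure on $\mathbb T^d$. Corollary~\ref{cor:MZ} then yields the following.

\begin{proposition}\label{prop:trig}
Let $Q\subset\Z^d$ be finite and non-empty, and let $0<\eps\le1$. For every $m\ge C_0^2|Q|/\eps^2$, there are $t_1,\dots,t_m\in\mathbb T^d$ such that
\[
(1-\eps)\|f\|_1\le\frac1m\sum_{j=1}^m|f(t_j)|\le(1+\eps)\|f\|_1\qquad\text{for all } f\in\mathcal T(Q).
\]
\end{proposition}

\begin{remark}
This includes all hyperbolic crosses, with a constant independent of $d$. The same bound, with $|Q|$ replaced by $\dim X$, holds for spherical polynomials of any degree on a sphere of any dimension. Indeed, rotation invariance forces $\Lambda=\dim X$.
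\end{remark}

\subsection{Bounds for band-limited functions}
Let $\Sigma\subset\R^d$ be compact, with Lebesgue measure $|\Sigma|>0$. Let $PW^1_\Sigma$ be the space of continuous $f\in L_1(\R^d)$ whose Fourier transform $\hat f(\omega)=\int f(t)e^{-2\pi i\ip{\omega,t}}dt$ vanishes outside $\Sigma$. The next statement is an $L_1$ analogue, for compact spectra, of the theorem of Nitzan, Olevskii and Ulanovskii \cite{NOU}. The sampling density depends on the measure of $\Sigma$ and not on its diameter.

\begin{proposition}\label{prop:PW}
Let $0<\eps\le1$ and $D\ge C_0^2|\Sigma|/\eps^2$. Tile $\R^d$ by a grid of closed cubes $(R_j)_{j\ge1}$ of volume $1/D$. Then there are points $t_j\in R_j$ such that
\[
(1-\eps)\|f\|_1\le\frac1D\sum_{j\ge1}|f(t_j)|\le(1+\eps)\|f\|_1\qquad\text{for all } f\in PW^1_\Sigma .
\]
\end{proposition}

\begin{proof}
We may assume $PW_\Sigma^1\ne\{0\}$. By Fourier inversion and Cauchy--Schwarz, this space lies in $L_2$ and satisfies \eqref{eq:NI} with $\Lambda=|\Sigma|$. Choose a Schwartz function $\phi$ with $\hat\phi=1$ on $\Sigma$. Then $f=f*\phi$, and therefore
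\begin{equation}\label{eq:PP}
\sum_j\sup_{R_j}|f|\le C'\|f\|_1,\qquad C'=\sup_{u\in\R^d}\sum_j\sup_{t\in R_j}|\phi(t-u)|<\infty .
\end{equation}

Let $X_1\subset X_2\subset\cdots$ be non-zero finite-dimensional subspaces whose union is dense in $PW^1_\Sigma$ for $\|\cdot\|_1$. Apply Theorem~\ref{thm:main} to $X_m$, with $\mu_j$ uniform on $R_j$ for $j\le m$. We obtain points $t_j^m\in R_j$ with
\[
\Big|\frac1D\sum_{j\le m}|f(t^m_j)|-\int_{R_1\cup\dots\cup R_m}|f|\Big|\le\eps\|f\|_1\qquad\text{for all } f\in X_m .
\]
Along a diagonal subsequence, $t_j^m\to t_j\in R_j$ for every $j$. By \eqref{eq:PP} and dominated convergence, the claim holds on $\bigcup_mX_m$. By \eqref{eq:PP} again, $f\mapsto\sum_j|f(t_j)|$ is continuous for $\|\cdot\|_1$, so the claim extends to $PW^1_\Sigma$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:density}}\label{app:density}
\paragraph{A smoothed modulus}
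Let $\kappa=1/(2\pi\Lambda)$ and $\chi(r)=\frac2\pi\int_0^r\arctan(\kappa s)\,ds$. For $r\ge0$,
\begin{equation}\label{eq:chi}
0\le\chi'(r)\le1,\qquad\chi''(r)=\frac{2\kappa/\pi}{1+\kappa^2r^2},\qquad r\chi'(r)-\chi(r)=2\Lambda\log(1+\kappa^2r^2).
\end{equation}
As $\chi$ is even and analytic, $g(y)=\chi(|y|)$ is smooth on $\R^2$, and $|\nabla g|\le1$. The eigenvalues of its Hessian are $\chi''(|y|)$ and $\chi'(|y|)/|y|$. Both lie in $[\chi''(|y|),\chi''(0)]$.

Set $H(x)=\int g(B_tx)\,d\mu(t)$. By dominated convergence, $H$ is $C^2$, and
\[
\ip{z,\nabla^2H(x)z}\ge\int\chi''(|B_tx|)\,|B_tz|^2\,d\mu(t)>0\qquad\text{for } z\ne0 .
\]
Writing $\ip{v,z}=\int\ip{B_tv,B_tz}\,d\mu$ and maximizing under the integral sign, we get
\begin{align}
\ip{v,\nabla^2H(x)^{-1}v}&=\max_z\big(2\ip{v,z}-\ip{z,\nabla^2H(x)z}\big)\notag\\
&\le\frac\pi{2\kappa}\int(1+\kappa^2|B_tx|^2)\,|B_tv|^2\,d\mu(t).\label{eq:inv}
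\end{align}

\paragraph{The density}
Since its derivative is positive definite, $\nabla H$ is a $C^1$ diffeomorphism from $\R^n$ onto an open set $O$. We have $\ip{\nabla H(x),z}\le\|f_z\|_1$ for all $z$, so $O\subset Z$, and $O$ is bounded. Denote the inverse map by $x(\xi)$. If $\xi\in O$ tends to a point outside $O$, then $\|x(\xi)\|\to\infty$; otherwise that point would be a value of $\nabla H$.

On $O$, let $\Phi(\xi)=\ip{\xi,x(\xi)}-H(x(\xi))$. With $x=x(\xi)$, we have $\nabla\Phi=x$ and $\nabla^2\Phi=\nabla^2H(x)^{-1}$. By \eqref{eq:chi},
\begin{equation}\label{eq:Phi}
\Phi(\xi)=2\Lambda\int\log(1+\kappa^2|B_tx|^2)\,d\mu(t)\ge2\log(1+\kappa^2\Lambda\|x\|^2).
\end{equation}
For the inequality, we bounded the concave function $a\mapsto\log(1+\kappa^2a)$ from below by its chord on $[0,\Lambda\|x\|^2]$ and used \eqref{eq:iso}.

Let $\rho$ be the probability density proportional to $e^{-\Phi}$ on $O$ and zero elsewhere. By \eqref{eq:Phi}, $(1+\|x\|^2)\rho$ is bounded on $O$ and tends to $0$ at its boundary. As $\nabla\rho=-\rho x$ on $O$, the function $\rho$ is Lipschitz on $\R^n$. Moreover, the matrix $J=\int_O\rho\,xx^\top d\xi$ is finite. Therefore
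\begin{equation}\label{eq:shift}
\int|\rho(\xi+v)-\rho(\xi)|\,d\xi\le\int_O\rho\,|\ip{x,v}|\,d\xi\le\|J\|^{1/2}\|v\| .
\end{equation}

\paragraph{Bounding $J$}
Fix a unit vector $v$. On $O$ we have
\[
\partial_v\big(\rho\ip{x,v}\big)=\rho\,\ip{v,\nabla^2H(x)^{-1}v}-\rho\,\ip{x,v}^2 .
\]
A line parallel to $v$ meets $O$ in a countable union of bounded open intervals, and $\rho\ip{x,v}$ tends to $0$ at their endpoints. So the two non-negative terms on the right have the same integral over each interval, and hence over $O$.

By \eqref{eq:iso}, $\int_O\rho\,|B_tx|^2\,d\xi=\operatorname{tr}(B_tJB_t^\top)\le2\Lambda\|J\|$ for every $t$. Combining this with \eqref{eq:inv} gives
\[
\ip{v,Jv}=\int_O\rho\,\ip{v,\nabla^2H(x)^{-1}v}\,d\xi\le\frac\pi{2\kappa}\big(1+2\kappa^2\Lambda\|J\|\big)=\pi^2\Lambda+\tfrac12\|J\| .
\]
Taking the supremum over $v$ yields $\|J\|\le2\pi^2\Lambda$, and \eqref{eq:shift} concludes the proof.\qed

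\section{Proof of Lemma~\ref{lem:KL}}\label{app:KL}
This is the argument of \cite{KL}. We use induction on $k$, for all $d$ at once; the case $k=0$ is clear. Let $P$ be the probability mass function of $Y$ and put $v=v_k$. On $\R^d\times\{0,1\}\subset\R^{d+1}$, define
\[
P'(y,0)=\tfrac12\max\{P(y+3v),P(y-3v)\},\qquad P'(y,1)=\tfrac12\min\{P(y+3v),P(y-3v)\}.
\]
This is a probability with mean $(\E Y,\beta)$, where $\beta=\frac12(1-\TV(Y,Y+6v))\ge1/3$.

Sorting a pair of numbers is an $\ell_1$ contraction. So for $j<k$, translating $P'$ by $(6v_j,0)$ changes it by at most $1/3$ in total variation. By induction, there are signs $\zeta_1,\dots,\zeta_{k-1}$ and a probability on the support of $P'$ with mean $(\E Y+\sum_{j<k}\zeta_jv_j,\ \beta)$.

Move each of its atoms $(y,0)$ to one of the points $y\pm3v$ that belongs to the support of $P$. This shifts the mean of the first $d$ coordinates by $av$, with $|a|\le3(1-\beta)\le2$. The atoms $(y,1)$ have total mass $\beta$, and for them both points $y\pm3v$ are available. By splitting these atoms we can shift the mean by any further $a'v$ with $|a'|\le1$. Choose $a'$ so that $\zeta_k=a+a'\in\{\pm1\}$. The resulting probability is carried by the support of $P$ and has mean $\E Y+\sum_{j\le k}\zeta_jv_j$.\qed

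\end{document}
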